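\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathrm N}
\newcommand{\p}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\Sel}{\mathrm{Sel}_2}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\vol}{\mathrm{vol}}

\title{\sffamily\bfseries Rank one twists of almost all hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a number field $K$ and a genus $g\ge1$. We prove that $100\%$ of the hyperelliptic curves over $K$ of genus $g$ with a rational Weierstrass point, ordered by height, have a quadratic twist whose Jacobian has Mordell--Weil group $\Z$. In particular, almost every elliptic curve over $K$ has a twist of rank exactly $1$. No rational torsion is assumed. The main new ingredient is a form of Schinzel's hypothesis on average in which the factorisation of a polynomial $f$ modulo its own prime value $f(x)$ is prescribed.
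\end{abstract}

\section{Introduction}
\subsection{Background and results}

An elliptic curve or hyperelliptic Jacobian over a number field $K$ is expected to have many quadratic twists of rank $1$, unless root numbers rule this out. For arbitrary $K$ this has been proved under a strong torsion hypothesis. Koymans--Pagano \cite{KP} treat generic elliptic curves with full rational $2$-torsion. Koymans--Morgan \cite{KM} treat generic curves $y^2=f(T)$ of any genus for which $f$ has odd degree and splits into linear factors. The splitting is what allows them to use linear patterns of primes, and it confines these results to a set of curves of density zero. We prove the existence of rank $1$ twists for a set of curves of density one.

Put $k=[K:\Q]$, and let $\|a\|$ be the largest absolute value of a conjugate of $a\in K$. Define
\[
\cM_n(X)=\{T^n+c_1T^{n-1}+\dots+c_n\in O_K[T]:\ \|c_i\|\le X^i\text{ for all }i\},
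\]
and let $\cF_n(X)$ be the subset on which $c_1=0$. For separable $f$ and $d\in K^\times$, write $C^d$ for the smooth projective curve $dy^2=f(T)$ and $J^d$ for its Jacobian. Put $C=C^1$ and $J=J^1$.

\begin{theorem}\label{tMain}
Let $K$ be a number field, let $g\ge1$ and put $n=2g+1$. For all but $o(|\cF_n(X)|)$ of the polynomials $f\in\cF_n(X)$, as $X\to\infty$, the Galois group of $f$ is $S_n$ and there are at least $X^k/(\log X)^n$ classes $d\in K^\times/K^{\times2}$ such that
\[
J^d(K)\cong\Z\qquad\text{and}\qquad \Sha(J^d/K)[2]=0.
\]
If $g\ge2$, then moreover $C^d$ has exactly three $K$-rational points for each of these $d$.
\end{theorem}

The same density statement holds for isomorphism classes of curves ordered by the usual weighted height (see \S\ref{ssCount}). Since $\mathrm{rk}\,J(K(\sqrt d))=\mathrm{rk}\,J(K)+\mathrm{rk}\,J^d(K)$, the case $g=1$ gives the following.

\begin{corollary}
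Over any number field, $100\%$ of elliptic curves have a quadratic twist of rank exactly $1$, and so gain rank exactly $1$ in some quadratic extension.
\end{corollary}

For $n\ge5$, Zarhin \cite{Zar} has shown that $\mathrm{End}(J_{\overline K})=\Z$ whenever $f$ has Galois group $S_n$. So the rank $1$ Jacobians in Theorem \ref{tMain} are absolutely simple, and we recover the existence of such Jacobians in every dimension \cite[Corollary 1.5]{KM}.

Theorem \ref{tMain} rests on a result about prime values which may be useful elsewhere. Note that $T-x$ divides $f(T)$ modulo $f(x)$.

\begin{theorem}\label{tPrimes}
Fix $n\ge3$, a partition $\lambda$ of $n-1$, a positive integer $M$ divisible by $n!$, and $A>0$. The following holds for all $f\in\cF_n(X)$ with $f\equiv T^n\bmod M$, apart from $O(|\cF_n(X)|(\log X)^{-A})$ exceptions. There are at least $X^k/(\log X)^n$ prime ideals of the form $(f(x))$, where
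\[
x\in O_K,\qquad x\equiv1\bmod M,\qquad \|x-10X\|\le X,
\]
such that $f(T)/(T-x)$ is separable with factorisation type $\lambda$ modulo $f(x)$.
\end{theorem}

Theorem \ref{tMain} does not decide the question for any one given curve, and for each curve it supplies only finitely many twists. Its proof uses two statistical results, stated in \S\ref{ssCount}. These are published for $K=\Q$; for general $K$ we take them from the preprints \cite{BSW2,Oll}. Theorem \ref{tPrimes} uses neither.

\subsection{Related results}

Over $\Q$, every elliptic curve has twists of rank $1$, by the theorems of Gross--Zagier and Kolyvagin and non-vanishing results for $L$-functions. A proof of Goldfeld's density conjecture has recently been announced \cite{OAI}. These arguments use Heegner points, which are unavailable over a general number field or on a general Jacobian. To our knowledge, Theorem \ref{tMain} is new for elliptic curves over general $K$, and for $g\ge2$ it is new even over $\Q$.

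Selmer groups of twists are much better understood than ranks, through the work of Mazur--Rubin \cite{MR} and Smith \cite{Smi} among others. To pass from Selmer rank $1$ to rank $1$ one needs either the finiteness of $\Sha$ or an explicit point. Koymans--Pagano \cite{KP} and, independently, Zywina \cite{Zyw1} combined an explicit point with Kai's theorem on linear patterns of primes \cite{Kai1}. Zywina \cite{Zyw2} has since realised each rank $r\le4$ by infinitely many elliptic curves over every number field, again with rational $2$-torsion. Achenjang--Woo \cite{AW} allow one quadratic form alongside the linear ones over $\Q$. We take from this line of work, and from \cite{KM} in particular, the plan of making an auxiliary twist and then twisting by a value of $f$.

Schinzel's hypothesis for almost all integer polynomials is due to Skorobogatov--Sofos \cite{SS}; see also \cite{BST,KWX}. The new feature of Theorem \ref{tPrimes} is a Frobenius condition in the splitting field of $f$ itself. This field moves with $f$, and its discriminant is typically larger than the primes in question.

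\subsection{Overview of the paper and method of proof}

Section \ref{sPrelim} collects facts about descent, about counting polynomials, and about primes. Section \ref{sMain} contains the main argument.

For $m,x\in O_K$ put $q=m^nf(x/m)$. The curve $C^{mq}$ has a rational point with $T=x/m$. We choose $m$ to annihilate the $2$-Selmer group, and then $x$ so that $q$ is prime and $f$ has just two irreducible factors modulo $q$. The prime $q$ can then raise the Selmer rank by at most $1$. We show in \S\ref{ssAux} that $m$ can usually be taken of size $(\log X)^{O(1)}$, which is small enough for Theorem \ref{tPrimes} to supply $x$.

The main difficulty is Theorem \ref{tPrimes}. A direct variance computation leads to character sums modulo $f(x)f(x')$ that are too short to estimate by completion. We use a symmetry instead. Write $f=Th(T)+q$. The condition that $q$ is prime and $h$ has type $\lambda$ modulo $q$ is invariant under $h(T)\mapsto h(T+j)$. This operation does not commute with $f(T)\mapsto f(T+x)$, and an iterated commutator of the two is a shift of $q$ alone. Repeated use of Cauchy--Schwarz, in the manner of the Mautner phenomenon from ergodic theory, replaces the average over $x$ by an average over such shifts. Along these shifts the field defined by $h$ stays fixed, and a large sieve applies.

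\section{Preliminaries}\label{sPrelim}

Implied constants may depend on $K$, on $n$ and on parameters declared to be fixed, but never on $X$ or $f$. We always take $X$ large. An integral basis identifies $O_K$ with $\Z^k$ and normalises volume on $K\otimes\mathbb R$. We write $\Nm$ for the absolute norm, $\E$ for an average, and $e(t)=e^{2\pi it}$.

\subsection{Descent and quadratic twists}

Let $f\in O_K[T]$ be monic of odd degree $n\ge3$, with discriminant $\Delta\ne0$. Each $J^d[2]$ is identified with the module $V\subset\F_2^n$ of even weight vectors, indexed by the roots of $f$. If $v\nmid2\Delta$ and $f$ has $t$ irreducible factors modulo $v$, then $\dim J(K_v)[2]=t-1$. Let $\mathcal S_v(J^d)\subset H^1(K_v,V)$ be the image of the local Kummer map.

\begin{lemma}\label{lLocal}
Let $v\nmid2$ be a finite place with $v(\Delta)\le1$ and $v(d)=0$. Then $\mathcal S_v(J^d)=H^1_{\rm ur}(K_v,V)$.
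\end{lemma}

\begin{proof}
The Weierstrass model of $C$ is regular at $v$ and has geometrically integral special fibre. The N\'eron model of $J$ therefore has connected special fibre \cite[\S9.5]{BLR}, so $J^d(K_v^{\rm ur})\cong J(K_v^{\rm ur})$ is $2$-divisible. Hence $\mathcal S_v(J^d)\subset H^1_{\rm ur}(K_v,V)$. Both groups have order $|J(K_v)[2]|$.
\end{proof}

The next lemma is a case of the comparison of Mazur--Rubin and Harpaz; see \cite[Lemma 2.14]{KM}.

\begin{lemma}\label{lCompare}
Let $\Sigma$ be a finite set of primes not dividing $2\Delta$ at which $d$ has odd valuation. Suppose that $\mathcal S_v(J^d)=\mathcal S_v(J)$ for all $v\notin\Sigma$, and that $\Sel(J)\to\bigoplus_{v\in\Sigma}H^1(K_v,V)$ is injective. Then
\[
\dim\Sel(J)+\dim\Sel(J^d)\le\sum_{v\in\Sigma}\dim J(K_v)[2].
\]
\end{lemma}

\begin{proof}
The two Selmer groups have the same kernel of restriction to $\Sigma$, so both inject. Their images meet trivially, since $\mathcal S_v(J)\cap\mathcal S_v(J^d)=0$ for $v\in\Sigma$ \cite[Lemma 2.12]{KM}. Both lie in the image of the Selmer group with no conditions at $\Sigma$. By Poitou--Tate duality, that image has dimension $\frac12\sum_{v\in\Sigma}\dim H^1(K_v,V)$, which is the stated bound.
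\end{proof}

Say that a finite group has \emph{property} (Q) if it has exactly one maximal normal subgroup, and this subgroup has index $2$. The groups $S_r$ with $r\ge2$ have property (Q). A Galois extension of $K$ with such a group contains a unique quadratic extension. Two such extensions are linearly disjoint if their quadratic subfields differ.

\begin{lemma}\label{lGroup}
The group $V\rtimes S_n$ has property {\rm(Q)}. If $f$ has Galois group $S_n$ and $\alpha$ is a cocycle representing a nonzero class in $H^1(K,V)$, then $\sigma\mapsto(\alpha(\sigma),\sigma)$ maps $G_K$ onto $V\rtimes S_n$.
\end{lemma}

\begin{proof}
As $n$ is odd, $V$ is a nontrivial irreducible $S_n$-module, and $\F_2^n=V\oplus\F_2$. The subgroup $V$ is abelian, normal and contained in the commutator subgroup, so it dies in every simple quotient. This proves (Q). By Shapiro's lemma, $H^1(S_n,\F_2^n)$ has dimension $1$. So does $H^1(S_n,\F_2)$, whence $H^1(S_n,V)=0$. Thus $\alpha$ restricts to a nonzero equivariant homomorphism on $G_{K(V)}$, and this is onto by irreducibility.
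\end{proof}

\subsection{Counting polynomials}\label{ssCount}

Let $\Omega\subset\{\|a\|\le Q\}$ be convex, and let $\mathfrak a$ be an ideal with $\Nm\mathfrak a\le Q$. Splitting into classes modulo the integer $\Nm\mathfrak a$ gives, for any $b\in O_K$,
\begin{equation}\label{eLattice}
\#\{a\in\Omega\cap O_K:a\equiv b\bmod\mathfrak a\}=\vol(\Omega)/\Nm\mathfrak a+O(Q^{k-1}).
\end{equation}

\begin{lemma}\label{lThin}
Fix $r\ge2$. In either of $\cM_r(X)$ and $\cF_r(X)$, the proportion of polynomials whose Galois group is not $S_r$ is $O(X^{-1/9})$. So is the proportion with $K(\sqrt\Delta)=K'$, uniformly over quadratic extensions $K'/K$.
\end{lemma}

\begin{proof}
Assign a partition of $r$ to each prime with $X^{1/8}<\Nm\p\le2X^{1/8}$. A proportion $\gg1$ of the monic polynomials modulo $\p$ are separable of the assigned type. By translation this is also true of those with $c_1=0$. By \eqref{eLattice}, these events are pairwise independent up to errors $O(X^{-3/4})$. Chebyshev's inequality shows that the proportion of polynomials for which none of them occurs is $O(X^{-1/8}\log X)$.

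A proper subgroup of $S_r$ misses a conjugacy class, which gives the first claim. For the second, we may assume that $K'$ arises from some member of the family, so that only $O(1)$ of our primes ramify in it. Discard these. Assign an odd cycle type to the primes that split in $K'$, and an even type to the others.
\end{proof}

For $\kappa\in\{1,2\}$, call two monic polynomials over $K$ \emph{$\kappa$-equivalent} if their coefficients satisfy $c_i'=u^{\kappa i}c_i$ for some $u\in K^\times$. Order the classes by the height on weighted projective space with weights $\kappa i$, as in \cite[\S2.2]{BSW2}. Let $n\ge3$ be odd. We use the following two results.

\begin{itemize}
\item[(a)] The average of $|\Sel(J)|$ over $2$-equivalence classes of separable monic polynomials of degree $n$ is at most $3$. This is \cite[Theorem 5]{BSW2}, and is due to Bhargava--Gross \cite{BG} over $\Q$.
\item[(b)] Among $1$-equivalence classes with $c_1=0$, consider those for which, at some prime with $\Nm\p>R$, a $\p$-minimal member has discriminant divisible by $\p^2$. Their upper density tends to $0$ as $R\to\infty$. This is the qualitative form of the tail estimate in Oller's squarefree sieve \cite{Oll} for the family $A_{n-1}$. Over $\Q$ it is due to Bhargava--Shankar--Wang \cite{BSW1}.
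\end{itemize}

\begin{proposition}\label{pStat}
For each $\epsilon>0$ there are integers $s_0$ and $R$ such that, for large $X$, all but a proportion $\epsilon$ of the $f\in\cF_n(X)$ are separable, have $\dim\Sel(J)\le s_0$, and have $\p^2\nmid\Delta$ whenever $\Nm\p>R$.
\end{proposition}

\begin{proof}
We compare classes with boxes, either with or without the condition $c_1=0$. A polynomial in the box of size $X$ has height at most $X^{k/\kappa}$. Conversely, a class of height at most $X^{k/\kappa}$ has a member in a box of size $O(X)$ \cite[\S2.2]{BSW2}.

Call $f$ \emph{$L$-typical} if every conjugate of $c_n$ has absolute value at least $X^n/L$, and every ideal whose square divides $c_n$ has norm at most $L$. The upper density of atypical polynomials tends to $0$ as $L\to\infty$. If $u$ carries a typical $f$ to another member of the box, then both $\|u\|$ and the norm of the denominator of $u$ are $O_L(1)$. So the map from typical polynomials to classes has fibres of size $O_L(1)$. A typical $f$ is also $\p$-minimal when $\Nm\p>L$.

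Choosing $L$ first, we can therefore transfer (b) to $\cF_n(X)$, and the bound on Selmer ranks implied by (a) to $\cM_n(X)$. Finally, $(f,x)\mapsto f(T+x)$ injects $\cF_n(X)\times\{\|x\|\le X\}$ into $\cM_n(O(X))$. Its image has positive density and it preserves the curve, so the Selmer bound passes to $\cF_n(X)$.
\end{proof}

The same comparison shows that there are $\asymp|\cF_n(X)|$ classes with $c_1=0$ and height at most $X^{k/2}$ under $2$-equivalence, all represented in $\cF_n(O(X))$. So Theorem \ref{tMain} implies its analogue for isomorphism classes.

\subsection{Frobenius elements in almost all fields}

The next result is a large sieve of Linnik's type. Much sharper results of this kind are in \cite{LTZ,LS}, and we follow those papers in using induced characters to avoid Artin's conjecture. We include a proof because we need arbitrary coefficients. A \emph{$G$-extension} comes with an identification of its Galois group with $G$.

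\begin{proposition}\label{pCheb}
Fix a group $G$ with property {\rm(Q)}, a class function $\phi$ on $G$ with mean zero, and $B,\epsilon>0$. There are $\eta>0$ and $A_0\ge6$ with the following property. Let $(\log X)^{A_0}\le Y\le X^B$, and let $a_\p$ be complex numbers with $|a_\p|\le1$. Then there is a set $\mathcal E$ of at most $X^\epsilon$ quadratic extensions of $K$ such that
\[
\Bigl|\sum_{\Nm\p\le Y,\ \p\text{ unramified in }L}a_\p\,\phi(\Frob_\p)\Bigr|\le Y^{1-\eta}
\]
for every $G$-extension $L/K$ with $|\mathrm{disc}\,L|\le X^B$ that contains no member of $\mathcal E$.
\end{proposition}

\begin{proof}
Consider the characters $\mathrm{Ind}_U^G\psi$ with $U$ cyclic and $\psi$ a nontrivial linear character. A class function orthogonal to all of them is constant on each cyclic subgroup, hence constant. So they span the class functions of mean zero, and we may assume that $\phi=\mathrm{Ind}_U^G\psi$.

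Let $L_1,\dots,L_R$ violate the inequality and have distinct quadratic subfields. It suffices to show that $R\le X^\epsilon$. Let $\chi_i$ be the multiplicative function supported on squarefree ideals with $\chi_i(\p)=\phi(\Frob_\p)$ if $\p$ is unramified in $L_i$, and $\chi_i(\p)=0$ otherwise.

For $i\ne j$ the compositum $L_iL_j$ has group $G\times G$. The Artin $L$-function of $\phi\boxtimes\overline\phi$ is then the Hecke $L$-function of the nontrivial character $\psi\boxtimes\overline\psi$. It is entire and has conductor $X^{O(1)}$. The Dirichlet series of $\chi_i\overline{\chi_j}$ differs from it by an Euler product that is holomorphic and at most $X^{O(1)}$ for $\mathrm{Re}\,s\ge3/4$. Mellin inversion and the convexity bound give a constant $B_1\ge1$ such that, for $Z\ge2$,
\begin{equation}\label{eOrth}
\sum_{\mathfrak n}\chi_i(\mathfrak n)\overline{\chi_j(\mathfrak n)}\,e^{-\Nm\mathfrak n/Z}\ll
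\begin{cases}X^{B_1}Z^{3/4}&\text{if }i\ne j,\\ Z(\log Z)^{O(1)}&\text{if }i=j.\end{cases}
\end{equation}
The second case is a divisor bound.

Let $\ell$ be the least integer with $Z:=Y^\ell\ge X^{8B_1}$. Then $\ell\ll\log X$ and $Z\le X^{8B_1+B}$. Put $S_i=\sum_{\Nm\p\le Y}a_\p\chi_i(\p)$, so that $|S_i|>Y^{1-\eta}$, and take $\eta\le1/4$. Let $\Theta_i$ be the coefficient of $t^\ell$ in $\prod_{\Nm\p\le Y}(1+ta_\p\chi_i(\p))$. On the circle $|t|=\ell/|S_i|$ this product equals $e^{tS_i}(1+O(\ell^2Y^{-1/2}))$. By the formulas of Cauchy and Stirling,
\[
\Theta_i=\frac{S_i^\ell}{\ell!}\bigl(1+O(\ell^{5/2}Y^{-1/2})\bigr).
\]
The error is $o(1)$ because $A_0\ge6$. Also $\ell\le Y^{2/A_0}$, so $|\Theta_i|\gg Z^{1-\eta-2/A_0}$.

Now $\Theta_i=\sum_{\Nm\mathfrak n\le Z}b_{\mathfrak n}\chi_i(\mathfrak n)$, where $|b_{\mathfrak n}|\le1$ and $b_{\mathfrak n}$ does not depend on $i$. Choose $\omega_i$ of modulus $1$ with $\omega_i\Theta_i=|\Theta_i|$. Cauchy--Schwarz and \eqref{eOrth} give
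\[
R^2Z^{2-2\eta-4/A_0}\ll Z\sum_{\mathfrak n}e^{-\Nm\mathfrak n/Z}\Bigl|\sum_i\omega_i\chi_i(\mathfrak n)\Bigr|^2\ll RZ^2(\log Z)^{O(1)}+R^2Z^{15/8}.
\]
If $2\eta+4/A_0<1/8$, then the last term is negligible, and $R\ll Z^{2\eta+4/A_0}(\log Z)^{O(1)}$. This is at most $X^\epsilon$ once $\eta$ and $1/A_0$ are small enough.
\end{proof}

\subsection{A model for the prime elements}

Put $\theta(q)=\log\Nm(q)$ if $q\in O_K$ generates a nonzero prime ideal, and $\theta(q)=0$ otherwise. Mitsui's theorem \cite{Mit}, in the form given in \cite[\S1.2]{Kai2}, provides a constant $c_K>0$ such that
\begin{equation}\label{eMitsui}
\sum_{q\in\Omega,\ q\equiv b\bmod r}\theta(q)=\frac{c_K\vol(\Omega)}{|(O_K/r)^\times|}+O_A\Bigl(\frac{Q^k}{(\log Q)^A}\Bigr).
\end{equation}
Here $\Omega\subset\{\|a\|\le Q\}$ is convex, $r\le(\log Q)^A$ is a positive integer, and $b$ is coprime to $r$.

Put $z=\exp(\sqrt{\log X})$. Define $\theta^\sharp(q)=c_K\prod_{\Nm\p\le z}(1-1/\Nm\p)^{-1}$ if $q$ has no prime factor of norm at most $z$, and $\theta^\sharp(q)=0$ otherwise. The nonzero value is $\asymp\log z$. For $P\ge1$, let $\mathfrak M(P)$ be the set of $\xi\in(\mathbb R/\Z)^k$ such that, for some integer $1\le r\le P$, every coordinate of $r\xi$ is within $PX^{-n}$ of an integer. Its measure is $O(P^{k+1}X^{-nk})$.

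\begin{lemma}\label{lMajor}
Fix $A,B>0$. Uniformly for $\xi\in\mathfrak M((\log X)^B)$,
\[
\sum_{\|q\|\le X^n}(\theta(q)-\theta^\sharp(q))\,e(\xi\cdot q)\ll X^{nk}(\log X)^{-A}.
\]
\end{lemma}

\begin{proof}
Apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, whose proof works equally for ideals, with level $X^{1/4}$ and with \eqref{eLattice} as input. It shows that $\theta^\sharp$ also satisfies \eqref{eMitsui} for $Q=X^n$. Residue classes not coprime to $r$ contribute $(\log X)^{O(1)}$ to $\theta$ and nothing to $\theta^\sharp$.

Now cut the range of $q$ into classes modulo $r$ and into $O((\log X)^{kB'})$ convex pieces of diameter $X^n(\log X)^{-B'}$, where $B'=A+B+1$. On each part $e(\xi\cdot q)$ is constant up to $O((\log X)^{-A-1})$. Apply \eqref{eMitsui} for both functions, with a sufficiently large exponent.
\end{proof}

\section{Twisting and prime values}\label{sMain}

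We first isolate the properties of a twist that force rank $1$. We then construct the two factors of such a twist in turn.

\subsection{Suitable twists}

Let $f\in O_K[T]$ be monic and irreducible of degree $n=2g+1$. Let $M$ be a positive integer divisible by $8$ and by every prime whose square divides $\Delta$. For $m\in O_K$ put $f_m(T)=m^nf(T/m)$.

\begin{definition}
A prime element $\pi$ is \emph{admissible} if it is totally positive, $\pi\equiv1\bmod M$, and $f$ is separable of type $(1,n-1)$ modulo $\pi$.

An \emph{auxiliary twist} is an element $m=M^2\pi_1\cdots\pi_s$, where $s=\dim\Sel(J)$, the $\pi_i$ are pairwise coprime admissible primes, and $\Sel(J)\to\bigoplus_iH^1(K_{\pi_i},V)$ is injective.

A \emph{suitable twist} is an element $d=mq$, where $m$ is an auxiliary twist and $q=f_m(x)$, with $x\in O_K$, is an admissible prime not dividing $m$ whose residue characteristic $p$ exceeds $2k+3$.
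\end{definition}

\begin{theorem}\label{tSuitable}
If $d$ is suitable, then $J^d(K)\cong\Z$ and $\Sha(J^d/K)[2]=0$. If also $g\ge2$, then $|C^d(K)|=3$.
\end{theorem}

\begin{proof}
Let $\Sigma=\{\pi_1,\dots,\pi_s,q\}$. The element $d$ is a square at the infinite places and at the primes dividing $M$. At every other place outside $\Sigma$, Lemma \ref{lLocal} applies to both $J$ and $J^d$. We have $\dim J(K_v)[2]=1$ for $v\in\Sigma$, so Lemma \ref{lCompare} gives $\dim\Sel(J^d)\le(s+1)-s=1$.

The extension $K'=K_q(\sqrt d)$ of $K_q$ is ramified, and $J$ has good reduction at $q$. View $J^d(K)$ inside $J(K')$. The nontrivial automorphism of $K'/K_q$ negates each $Q\in J^d(K)$ and acts trivially on the residue field. So $2Q$ lies in the kernel of reduction, which is torsion-free because $e(K'/\Q_p)\le2k<p-1$. As $f$ is irreducible, $J^d(K)[2]=0$. Hence $J^d(K)$ is torsion-free.

The point $P=(x/m,m^{-g-1})$ lies on $C^d$, and $[P]-[\infty]$ is nonzero. So the rank is at least $1$. The descent sequence now gives $J^d(K)\cong\Z$ and $\Sha(J^d/K)[2]=0$.

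For $g\ge2$ we use Stoll's form of Chabauty's method for twists \cite{Sto}. View $C^d(K)$ inside $C(K')$. As above, each of its points reduces to a Weierstrass point that is rational over the residue field. There are two such points: the reductions of $\infty$ and of $W=(a,0)$, where $a$ is the unique root of $f$ in $K_q$.

The regular differentials on $C_{K'}$ that annihilate $J^d(K)$ form a space of dimension at least $g-1$. Let $\overline\Omega$ be its reduction, which has the same dimension. Suppose that such a differential $\omega$ has nonzero reduction, vanishing to order $\nu\le2$ at some point. Since $p>e(K'/\Q_p)+\nu+1$, Strassman's theorem shows that $\int_\infty\omega$ has at most $\nu+1$ zeros in the corresponding residue disc of $C(K')$.

The disc of $W$ contains three zeros: $W$, $P$ and the hyperelliptic conjugate $\iota P$. So every element of $\overline\Omega$ vanishes at $\overline W$, and
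\[
\overline\Omega=\{(T-\overline a)\,b(T)\,dT/y:\ \deg b\le g-2\}.
\]
This space contains a form vanishing to order exactly $2$ at $\overline W$, and a form not vanishing at infinity. Thus $C^d(K)\subset\{\infty,W,P,\iota P\}$. The point $W$ is not $K$-rational, and the other three are.
\end{proof}

\subsection{Finding prime elements}\label{ssPrimes}

In this subsection we prove Theorem \ref{tPrimes}, so $n\ge3$ may have either parity. Let $\mathcal V$ be the set of monic polynomials of degree $n$ over $O_K$, and write its elements as $f=Th+q$ with $q\in O_K$. For $y\in O_K$ and $j\in\Z$, define permutations of $\mathcal V$ by
\[
\tau_yf=f(T+y),\qquad u_jf=T\,h(T+j)+q.
\]
Let $\rho$ be the proportion of elements of $S_{n-1}$ with cycle type $\lambda$. Put $w(f)=\theta(q)/\rho$ if $q$ is prime and $h$ is separable of type $\lambda$ modulo $q$, and $w(f)=0$ otherwise. Then $w(\tau_xf)>0$ exactly when $f(x)$ is a prime with the required factorisation property. The function
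\[
F_0(f)=w(f)-\theta^\sharp(q)
\]
is invariant under every $u_j$. We write $[\gamma,u]=\gamma^{-1}u^{-1}\gamma u$.

\begin{lemma}\label{lComm}
The commutator $[\cdots[[\tau_y,u_{j_1}],u_{j_2}],\dots,u_{j_{n-1}}]$ acts on $\mathcal V$ by
\[
f\longmapsto f+(n-1)!\,y\,j_1\cdots j_{n-1}.
\]
\end{lemma}

\begin{proof}
Extend the operators linearly to polynomials of degree at most $n$. Then $\tau_y=\exp(yD)$ and $u_j=\exp(jD_0)$, where $DT^i=iT^{i-1}$, $D_0T^i=(i-1)T^{i-1}$ for $i\ge1$, and $D_01=0$.

Suppose that $\gamma=1+N+\cdots$, where $N$ lowers degrees by exactly $i$ and the omitted terms lower them by more. Then $[\gamma,u_j]=1+j(ND_0-D_0N)+\cdots$, where the omitted terms lower degrees by more than $i+1$. After $n-1$ steps the omitted terms vanish, and the commutator equals
\[
1+y\,j_1\cdots j_{n-1}\sum_{i=0}^{n-1}(-1)^i\binom{n-1}{i}D_0^iDD_0^{n-1-i}.
\]
The sum kills all polynomials of degree less than $n$. The polynomial $DD_0^{n-1-i}T^n$ is a multiple of $T^i$, and $D_0^iT^i=0$ for $i\ge1$. So only $i=0$ contributes, and it sends $T^n$ to $(n-1)!$.
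\end{proof}

Next we study $F_0$ along shifts of the constant term. For $h\in\cM_{n-1}(X)$ put
\[
S_h(\xi)=\sum_{\|q\|\le X^n}F_0(Th+q)\,e(\xi\cdot q).
\]

\begin{lemma}\label{lFibre}
Fix $A,B>0$. Uniformly for $\xi\in\mathfrak M((\log X)^B)$,
\[
\E_{h\in\cM_{n-1}(X)}|S_h(\xi)|^2\ll X^{2nk}(\log X)^{-A}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lMajor}, we may replace $\theta^\sharp$ by $\theta$. Fix $\xi$, put $Y=X^{nk}$, and set
\[
a_\p=\log\Nm\p\sum_{(q)=\p,\ \|q\|\le X^n}e(\xi\cdot q).
\]
These numbers do not depend on $h$ and vanish for $\Nm\p>Y$. By Dirichlet's unit theorem they are $O((\log X)^k)$.

Suppose that $h$ has Galois group $S_{n-1}$. Its splitting field has discriminant $X^{O(1)}$. Apart from the $O(\log X)$ primes dividing the discriminant of $h$, our sum is $\sum_\p a_\p\phi(\Frob_\p)$, where $\phi=\rho^{-1}1_\lambda-1$ has mean zero. Proposition \ref{pCheb}, with $\epsilon=1/20$, bounds the sum by $O(Y^{1-\eta}(\log X)^k)$ unless the quadratic subfield lies in a set of size at most $X^{1/20}$.

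By Lemma \ref{lThin}, the $h$ not covered by this argument form a proportion $O(X^{1/20-1/9})$. For them we use the trivial bound $O(Y\log X)$.
\end{proof}

The following proposition is the central estimate.

\begin{proposition}\label{pKey}
Fix $B\ge1$ and put $H=\lfloor X(\log X)^{-B}\rfloor$. Let $\mathcal Y\subset O_K$ be the set of elements with all coordinates in $[1,H]$, and let $F=F_0\cdot1_{\cM_n(X)}$. Then
\[
\sum_{f\in\mathcal V}\bigl|\E_{y\in\mathcal Y}F(\tau_{My}f)\bigr|^2\ll|\cM_n(X)|\,(\log X)^{2-B/2^n}.
\]
\end{proposition}

\begin{proof}
Put $\delta=(\log X)^{-B/2}$. Since $F\ll\log X$, we may divide $F$ by a constant times $|\cM_n(X)|^{1/2}\log X$ to obtain a real function $\Phi$ with $|\Phi|\le|\cM_n(X)|^{-1/2}$. It has norm at most $1$ in $\ell^2(\mathcal V)$. Permutations of $\mathcal V$ act unitarily on this space, and we put $\varphi(\gamma)=\langle\gamma\Phi,\Phi\rangle$. We must prove that
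\[
E_0:=\E_{y,y'\in\mathcal Y}\,\varphi(\tau_{M(y-y')})\ll\delta^{1/2^{n-1}}.
\]

\paragraph{Passing to commutators.}
For $|j|\le H$, the map $u_j$ fixes $q$ and moves the $i$th coefficient of an element of $\cM_n(X)$ by $O(HX^{i-1})$. So it moves only a proportion $O(H/X)$ of the box outside the box. As $F_0$ is invariant,
\[
\|u_j\Phi-\Phi\|_2\ll\delta.
\]
Hence multiplying any $\gamma$ on either side by $u_j$ changes $\varphi(\gamma)$ by $O(\delta)$.

Let $a,b$ be independent and uniform in $\{1,\dots,H\}$, and let $j=b-a$. Then $\varphi(\gamma)=\langle\E_au_a\gamma\Phi,\Phi\rangle+O(\delta)$. By Cauchy--Schwarz,
\begin{equation}\label{eMautner}
\varphi(\gamma)^2\le\E_j\,\varphi(\gamma^{-1}u_{-j}\gamma)+O(\delta)=\E_j\,\varphi([\gamma,u_j])+O(\delta),
\end{equation}
uniformly in $\gamma$.

Take independent copies $j_1,\dots,j_{n-1}$ of $j$. Define $\gamma_0=\tau_{M(y-y')}$, $\gamma_i=[\gamma_{i-1},u_{j_i}]$ and $E_i=\E\,\varphi(\gamma_i)$. By \eqref{eMautner} we have $E_{i-1}^2\le E_i+O(\delta)$. Therefore
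\[
E_0^{2^{n-1}}\le|E_{n-1}|+O(\delta),
\]
and it remains to show that $E_{n-1}\ll\delta$.

\paragraph{Fourier analysis in the constant term.}
Put $c=(n-1)!\,M$. By Lemma \ref{lComm}, $\gamma_{n-1}$ fixes $h$ and shifts $q$ by $c(y-y')j_1\cdots j_{n-1}$. Parseval's identity, applied for each $h$, gives
\[
E_{n-1}=\int_{(\mathbb R/\Z)^k}W\,d\mu,\qquad W(\xi)=\E_{j_1,\dots,j_{n-1}}\bigl|\E_{y\in\mathcal Y}\,e(c\,j_1\cdots j_{n-1}\,\xi\cdot y)\bigr|^2.
\]
Here $\mu$ is a positive measure of mass at most $1$, with density $O(X^{-nk}\,\E_h|S_h(\xi)|^2)$.

Suppose that $W(\xi)\ge\delta$. Each value of $j$ has probability at most $1/H$. So there are at least $\frac12\delta H^{n-1}$ tuples in $(-H,H)^{n-1}$ for which the squared average over $y$ is at least $\delta/2$. For these tuples, summing geometric series gives
\[
\mathrm{dist}(c\,j_1\cdots j_{n-1}\,\xi_i,\Z)\ll(\delta H)^{-1}\qquad(1\le i\le k).
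\]
We use Vinogradov's lemma \cite[Lemma 3.2]{GT}: if $0<\beta<1/2$, $\epsilon\le\beta/4$, and $\mathrm{dist}(\alpha j,\Z)\le\epsilon$ for at least $\beta H$ integers $j\in[1,H]$, then $\mathrm{dist}(r\alpha,\Z)\ll\epsilon\beta^{-O(1)}/H$ for some integer $1\le r\ll\beta^{-O(1)}$.

For $\gg\delta H^{n-2}$ choices of $j_1,\dots,j_{n-2}$ there are $\gg\delta H$ values of $j_{n-1}$, which by symmetry we may take positive. Apply the lemma to each such choice, and make $r$ the same for a proportion $\delta^{O(1)}$ of them by pigeonholing. This removes one variable and gains a factor $H$, at the cost of a power of $\delta$. After $n-1$ such steps we obtain integers $1\le r_i\ll\delta^{-O(1)}$ with
\[
\mathrm{dist}(c\,r_i\xi_i,\Z)\ll\delta^{-O(1)}H^{-n}.
\]
Taking $r=c\,r_1\cdots r_k$ shows that $\xi\in\mathfrak M(P)$, where $P=(\log X)^{B'}$ for a constant $B'$ depending on $B$.

Since $0\le W\le1$, it follows that $E_{n-1}\le\delta+\mu(\mathfrak M(P))$. By Lemma \ref{lFibre},
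\[
\mu(\mathfrak M(P))\ll P^{k+1}X^{-nk}\cdot X^{-nk}\cdot X^{2nk}(\log X)^{-A}
\]
for every fixed $A$. This is $O(\delta)$ when $A$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tPrimes}]
Let $\mathcal X$ be the set of $x\equiv1\bmod M$ with $\|x-10X\|\le X$. Choose $X_1\asymp X$ so that $\tau_xf\in\cM_n(X_1)$ whenever $f\in\cF_n(X)$ and $\|x\|\le12X$. We use Proposition \ref{pKey}, and define $\theta^\sharp$, with $X_1$ in place of $X$.

Translating $\mathcal X$ by $My$, for $y\in\mathcal Y$, changes $O(HX^{k-1})$ of its elements. Hence, for $f\in\cF_n(X)$,
\[
\sum_{x\in\mathcal X}F_0(\tau_xf)=\sum_{x\in\mathcal X}\E_{y\in\mathcal Y}F(\tau_{My}\tau_xf)+O\bigl(X^k(\log X)^{1-B}\bigr).
\]
The map $(f,x)\mapsto\tau_xf$ is injective, since $\tau_xf$ has $c_1=nx$. Also $|\cM_n(X_1)|\asymp|\cF_n(X)|X^k$. Cauchy--Schwarz and Proposition \ref{pKey}, with $B$ large, give
\[
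\sum_{f\in\cF_n(X)}\Bigl|\sum_{x\in\mathcal X}F_0(\tau_xf)\Bigr|\ll|\cF_n(X)|\,X^k(\log X)^{-A-n}.
\]
So the inner sum is at most $X^k(\log X)^{-n}$ in absolute value, outside an exceptional set of the permitted size.

Now suppose that $f\equiv T^n\bmod M$. For $x\in\mathcal X$ the value $f(x)$ is coprime to $M$. Modulo a prime $\p\nmid M$, the polynomial $f$ has at most $n<\Nm\p$ roots. The fundamental lemma and \eqref{eLattice} therefore give, uniformly in $f$,
\[
\sum_{x\in\mathcal X}\theta^\sharp(f(x))\gg X^k(\log z)^{1-n}\gg X^k(\log X)^{(1-n)/2}.
\]
For non-exceptional $f$ the same lower bound holds for $\sum_{x\in\mathcal X}w(\tau_xf)$. As $w\ll\log X$, there are $\gg X^k(\log X)^{-(n+1)/2}$ elements $x\in\mathcal X$ with $w(\tau_xf)>0$.

Finally, for $x\in\mathcal X$ we have
\begin{equation}\label{eSize}
\|f(x)/x^n-1\|\le\sum_{i\ge2}9^{-i}<\tfrac12.
\end{equation}
So every conjugate of $f(x)$ has size $\asymp X^n$. An ideal has only $O(1)$ generators of this kind, so it arises from $O(1)$ values of $x$. Since $(n+1)/2<n$, the theorem follows.
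\end{proof}

\subsection{Finding auxiliary twists}\label{ssAux}

We return to $n=2g+1$. Theorem \ref{tPrimes} saves only powers of $\log X$, so the auxiliary twist must be small.

\begin{proposition}\label{pAux}
Fix $s_0$ and a positive integer $M$ divisible by $8$. There is a constant $A_1$ such that all but $o(|\cF_n(X)|)$ of the $f\in\cF_n(X)$ have Galois group $S_n$ and the following property. If $\dim\Sel(J)\le s_0$, and every prime whose square divides $\Delta$ divides $M$, then $f$ has an auxiliary twist $m$ with $\|m\|\le(\log X)^{A_1}$.
\end{proposition}

\begin{proof}
Let $G=V\rtimes S_n$. Let $\mathcal C\subset G$ consist of the pairs $(v,\sigma)$ for which $\sigma$ has cycle type $(1,n-1)$ and $v\notin(\sigma-1)V$. This set is stable under conjugation. It is nonempty, because $V/(\sigma-1)V$ has dimension $1$ for such $\sigma$.

Suppose that $f$ has Galois group $S_n$. By Lemma \ref{lGroup}, each nonzero $\alpha\in\Sel(J)$ defines a $G$-extension $L_\alpha$ with quadratic subfield $K(\sqrt\Delta)$. It has bounded degree and is unramified at finite primes not dividing $2\Delta$. So $|\mathrm{disc}\,L_\alpha|\le X^B$ for a constant $B$.

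Apply Proposition \ref{pCheb} with $\phi=1_{\mathcal C}-|\mathcal C|/|G|$, $\epsilon=1/20$ and $Y=(\log X)^{A_0}$. For $a_\p$ take the indicator function of the set $\mathcal P$ of primes of norm at most $Y$ in the trivial narrow ray class modulo $M$. This set does not depend on $f$, and $|\mathcal P|\gg Y/\log Y$. By Lemma \ref{lThin}, all but $o(|\cF_n(X)|)$ polynomials have Galois group $S_n$ and $K(\sqrt\Delta)\notin\mathcal E$. Fix such an $f$.

For every nonzero $\alpha\in\Sel(J)$, there are $\gg Y/\log Y$ primes in $\mathcal P$ whose Frobenius in $L_\alpha$ lies in $\mathcal C$. Only $O(\log X)$ primes divide $2\Delta$, so we can choose one, $\p$, that does not. Then $f$ has type $(1,n-1)$ modulo $\p$. The restriction of $\alpha$ is nonzero in the one-dimensional space
\[
H^1_{\rm ur}(K_\p,V)\cong V/(\Frob_\p-1)V.
\]

Choose primes in this way one at a time, each time taking a nonzero $\alpha$ in the kernel of restriction to those already chosen. Each step lowers the dimension of the kernel by exactly $1$. After $s=\dim\Sel(J)$ steps the kernel is zero.

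Each chosen prime has a totally positive generator $\pi_i\equiv1\bmod M$. Totally positive units congruent to $1$ modulo $M$ have finite index in $O_K^\times$, so we can arrange that $\|\pi_i\|\ll Y^{1/k}$. Then $m=M^2\pi_1\cdots\pi_s$ is an auxiliary twist of the required size.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
Fix $\epsilon>0$. Take $s_0$ and $R\ge n$ as in Proposition \ref{pStat}, and put $M=8\cdot R!$. By Proposition \ref{pAux}, all but a proportion $\epsilon+o(1)$ of the $f\in\cF_n(X)$ have Galois group $S_n$ and an auxiliary twist $m=m(f)$ with $\|m\|\le\Lambda:=(\log X)^{A_1}$.

The polynomial $f_m$ lies in $\cF_n(\Lambda X)$ and is congruent to $T^n$ modulo $M$. Apply Theorem \ref{tPrimes} to $\cF_n(\Lambda X)$, with $\lambda=(n-1)$. The map $f\mapsto f_{m(f)}$ has fibres of size $O(\Lambda^k)$, and $|\cF_n(\Lambda X)|\le\Lambda^{O(1)}|\cF_n(X)|$. Taking $A$ large in terms of $A_1$, we find that $f_m$ is exceptional for only $o(|\cF_n(X)|)$ polynomials $f$.

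For each remaining $f$ we obtain at least $X^k/(\log X)^n$ pairwise coprime primes $q=f_m(x)$. Each satisfies $q\equiv1\bmod M$. By \eqref{eSize}, each is totally positive and has residue characteristic $\gg X^n$. Modulo $q$, the polynomial $f_m$ is the product of $T-x$ and an irreducible polynomial of degree $n-1\ge2$, so it is separable. Modulo a prime dividing $m$ it equals $T^n$, so $q\nmid m$. Hence $q$ is admissible for $f$, and $d=mq$ is suitable.

Different primes $q$ give different square classes, and Theorem \ref{tSuitable} applies to each of them. Since $\epsilon$ was arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.
\bibitem{BG} M. Bhargava and B. Gross, \emph{The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013.
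\bibitem{BSW1} M. Bhargava, A. Shankar and X. Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. 228 (2022).
\bibitem{BSW2} M. Bhargava, A. Shankar and X. Wang, \emph{Geometry-of-numbers methods over global fields II: Coregular representations}, arXiv:2604.16978.
\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem{BST} T. Browning, E. Sofos and J. Ter\"av\"ainen, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1}, arXiv:2212.10373.
\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Kai1} W. Kai, \emph{Linear patterns of prime elements in number fields}, preprint, 2023.
\bibitem{Kai2} W. Kai, \emph{Notes on Mitsui's Prime Number Theorem with Siegel zeros}, arXiv:2209.11816.
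\bibitem{KM} P. Koymans and A. Morgan, \emph{Constructing Jacobians of rank 1}, preprint, 2025.
\bibitem{KP} P. Koymans and C. Pagano, \emph{Elliptic curves of rank one over every number field}, preprint, 2025.
\bibitem{KWX} N. Kravitz, K. Woo and M. W. Xu, \emph{The distribution of prime values of random polynomials}, arXiv:2512.03292.
\bibitem{LS} R. Lemke Oliver and A. Smith, \emph{Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.
\bibitem{LTZ} R. Lemke Oliver, J. Thorner and A. Zaman, \emph{An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions}, Invent. Math. 235 (2024).
\bibitem{MR} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010).
\bibitem{Mit} T. Mitsui, \emph{Generalized prime number theorem}, Jpn. J. Math. 26 (1956).
\bibitem{Oll} M. Oller, \emph{Geometry-of-numbers over number fields and the density of ADE families of curves having squarefree discriminant}, arXiv:2505.11301.
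\bibitem{OAI} OpenAI, \emph{Goldfeld's analytic density conjecture and the 2-converse for elliptic curves}, preprint, 2026.
\bibitem{SS} A. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. 231 (2023).
\bibitem{Smi} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.
\bibitem{Sto} M. Stoll, \emph{Independence of rational points on twists of a given curve}, Compos. Math. 142 (2006).
\bibitem{Zar} Yu. Zarhin, \emph{Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. 7 (2000).
\bibitem{Zyw1} D. Zywina, \emph{Rank one elliptic curves and rank stability}, preprint, 2025.
\bibitem{Zyw2} D. Zywina, \emph{On the infinitude of elliptic curves over a number field with prescribed small rank}, arXiv:2602.10865.
\end{thebibliography}
\end{document}
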